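\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fgl}{\mathfrak{gl}}
\newcommand{\ot}{\otimes}
\newcommand{\ve}{\varepsilon}
\newcommand{\bg}{{\boldsymbol{\gamma}}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\bG}{\overline{\Gamma}}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sym}{Sym}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Lie algebra homology without stabilization]{The Loday--Quillen--Tsygan theorem without stabilization and the cohomology of $gc_N$}
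\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{17B56, 17B65, 17B69, 16E40}
\keywords{Lie algebra homology, Weyl algebra, general Lie conformal algebra, covariant algebra}

\begin{document}

\begin{abstract}
We introduce a class of associative algebras, called shift algebras, which contains the Weyl algebras, the algebra of differential operators on the circle and the generic quantum tori. For a shift algebra $A$ we prove that the homology of the Lie algebra $\fgl_N(A)$ is independent of $N\ge1$ in every degree. Hence it is freely generated by the cyclic homology of $A$, already for $N=1$. This determines the cohomology of the Lie algebra of polynomial differential operators in any number of variables. It also solves the problem, posed by Bakalov, Kac and Voronov, of computing the cohomology of the general Lie conformal algebra $gc_N$ with trivial coefficients. The proof realizes $A$ as a covariant algebra and descends a contracting homotopy from the algebra above it.
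\end{abstract}
\maketitle

\section{Introduction}

Several basic infinite-dimensional Lie algebras have the form $\fgl_N(A)$ for a unital associative algebra $A$, often with $N=1$. Among them are the Lie algebras of differential operators and the quantum torus Lie algebras. The homology of $\fgl_N(A)$ is understood in the limit $N\to\infty$. By the theorem of Loday--Quillen \cite{LQ} and Tsygan \cite{T}, there is an isomorphism of graded Hopf algebras
\begin{equation}\label{eq:LQT}
H_\bullet(\fgl_\infty(A))\cong\Sym\big(HC_{\bullet-1}(A)\big).
\end{equation}
The right side is the free graded-commutative algebra on the cyclic homology of $A$, with $HC_{k-1}(A)$ primitive of degree $k$. For finite $N$, the stability theorem of \cite{LQ} gives $H_k(\fgl_N(A))$ only for $k\le N$. It therefore says almost nothing about $A$ itself as a Lie algebra.

The central example is the Weyl algebra $\D_m$ of polynomial differential operators in $m$ variables. Feigin and Tsygan computed the cohomology of $\fgl_\infty(\D_m)$ (see \cite{FT1,FT2}). For the Lie algebra $\D_m$ itself, the case $m=1$ is treated in Feigin's note \cite{F}, and Shoikhet \cite{Sh} constructed cocycles of degrees $2m+1,2m+3,\dots$. The second cohomology has been computed for differential operators on the circle \cite{LiW} and for the quantum $2$-torus \cite{KPS}. To our knowledge, the full cohomology of $\D_m$ has remained unknown for $m\ge2$.

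A closely related question arose in the theory of conformal algebras. Bakalov, Kac and Voronov \cite{BKV} computed the cohomology of the finite simple Lie conformal algebras. Among their open problems is the computation, with trivial coefficients, for the general Lie conformal algebra $gc_N$. Su \cite{Su} obtained the answer in degrees at most $3$ for $N=1$ and in degrees at most $2$ for $N\ge2$.

In this paper we answer both questions in all degrees. We do so by showing that no stabilization is needed in \eqref{eq:LQT} for the following algebras.

\begin{dfn}\label{def:shift}
Let $\Gamma$ be a finitely generated abelian group, acting by automorphisms $\sigma^\gamma$ $(\gamma\in\Gamma)$ on a finitely generated commutative algebra $R$. A \emph{shift algebra} over $(R,\Gamma)$ is a graded associative algebra $A=\bigoplus_{\gamma\in\Gamma}A_\gamma$ with a homomorphism $R\to A_0$ such that:
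\begin{itemize}
\item[(S1)] $A$ is a flat left $R$-module, and $fa=a\,\sigma^\gamma(f)$ for $f\in R$ and $a\in A_\gamma$;
\item[(S2)] for each $\gamma\ne0$, the elements $f-\sigma^\gamma(f)$ $(f\in R)$ generate the unit ideal of $R$;
\item[(S3)] for each finite subset $S\subset\Gamma$, one has $1\in\sum_{\gamma\notin S}A_\gamma A_{-\gamma}$.
\end{itemize}
\end{dfn}

Our starting point is the reconstruction theorem of Chen, Liao, Tan and Wang \cite[Theorem 1.2]{CLTW}, which builds on \cite{GK,LiH}. They consider a Lie algebra whose brackets involve shifts by a group $\Gamma$. They replace each generator by a family of copies indexed by $\Gamma$, keep only the brackets in which the indices match, and recover the original algebra as a covariant algebra of the new one.

We apply this unfolding to $M=\Mat_N(A)$, using a finite quotient $\bG=\Gamma/n\Gamma$ as the set of indices. Let $\tM$ be the direct sum of copies $\{a^r\mid a\in M\}$ of $M$, one for each $r\in\bG$, with the multiplication
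\begin{equation}\label{eq:unfold}
a^r\,b^s=\delta_{s,\,r+\gamma}\,(ab)^r\qquad(a\in M_\gamma,\ b\in M,\ r,s\in\bG).
\end{equation}
The group $\bG$ permutes the copies, and the covariant algebra is $M$. The proof then has two steps.
\begin{itemize}
\item The algebra $\tM$ has many idempotents, even if $A$ is a domain. They give homological stability for $\tM$ in a range of degrees which can be made arbitrarily large by the choice of $n$.
\item The homotopy expressing this stability descends to $M$. We average it near each shifted diagonal of $(\operatorname{Spec}R)^k$, and glue the averages by induction on the size of the diagonals.
\end{itemize}
The outcome is our first main theorem, which is proved in Section 2.

\begin{thm}\label{thm:main1}
\begin{enumerate}
\item[(I)] Let $A$ be a shift algebra. Then all the inclusions
\[A=\fgl_1(A)\subset\fgl_2(A)\subset\fgl_3(A)\subset\cdots\]
induce isomorphisms in homology. Consequently,
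\[H_\bullet(\fgl_N(A))\cong\Sym\big(HC_{\bullet-1}(A)\big)\qquad\text{for every }N\ge1.\]
\item[(II)] Let $A$ be a finitely generated simple algebra. Suppose that $\ad x$ for some $x\in A$, or conjugation by some unit $x\in A$, is diagonalizable with infinitely many eigenvalues. Then $A\ot B$ is a shift algebra for every associative algebra $B$.
\end{enumerate}
\end{thm}

We write $\widetilde H^\bullet(gc_N)$ and $H^\bullet(gc_N)$ for the basic and the reduced cohomology of $gc_N$ with trivial coefficients, in the sense of \cite{BKV}. Our second main theorem is proved in Section 3.

\begin{thm}\label{thm:main2}
Let $m,N\ge1$, and let $\xi_k$ denote a generator of degree $k$.
\begin{enumerate}
\item[(I)] The cohomology ring $H^\bullet(\fgl_N(\D_m))$ is the exterior algebra $\Lambda(\xi_{2m+1},\xi_{2m+3},\xi_{2m+5},\dots)$.
\item[(II)] One has
\[\widetilde H^\bullet(gc_N)\cong\Lambda(\xi_3,\xi_5,\xi_7,\dots),\qquad
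H^k(gc_N)\cong\widetilde H^k(gc_N)\oplus\widetilde H^{k+1}(gc_N)\quad(k\ge0).\]
\end{enumerate}
\end{thm}

The case $m=N=1$ of (I) goes back to \cite{F}. The problem in \cite{BKV} also mentions the proper subalgebras of $gc_N$ of infinite rank, and we do not treat these.

Several ingredients of the proof have precedents. As an associative algebra, $\tM$ is the smash product of Cohen and Montgomery \cite{CM}. Periodic idempotents lie behind the computation for generalized Jacobi matrices in \cite{FT1}. The filtration by diagonals is due to Gelfand and Fuks (see \cite{Fu}), and an algebraic version for vector fields was developed by Hennion and Kapranov \cite{HK}. Theorem \ref{thm:main1} may also be compared with Rieffel's stability theorem for the unitary groups of noncommutative tori \cite{R}.

In Section 4 we apply Theorem \ref{thm:main1} to three further families: (i) differential operators on affine varieties with a $\C^\times$-action; (ii) the algebra $W_{1+\infty}$; (iii) quantum torus Lie algebras.

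All vector spaces and tensor products are over $\C$. Associative algebras and their homomorphisms are unital. Homology and cohomology of Lie algebras have trivial coefficients. We write $[k]=\{1,\dots,k\}$, and $E_{ij}$ denotes a matrix unit.

\section{Proof of Theorem \ref{thm:main1}}

In \S\S2.1--2.3, let $A$ be a shift algebra over $(R,\Gamma)$, let $N\ge2$, and set $M=\Mat_N(A)$. We grade $M$ entrywise and map $R$ to scalar matrices, so that (S1) holds for $M$.

\subsection{Some lemmas}
For an associative algebra $D$, the Chevalley--Eilenberg differential on $\Lambda^\bullet D$ is
\begin{equation}\label{eq:CE}
d(y_1\wedge\dots\wedge y_k)=\sum_{i<j}(-1)^{i+j+1}[y_i,y_j]\wedge y_1\wedge\cdots\widehat{y_i}\cdots\widehat{y_j}\cdots\wedge y_k .
\end{equation}
The adjoint action $c\mapsto u\cdot c$ of $u\in D$ commutes with $d$ and satisfies Cartan's formula
\begin{equation}\label{eq:cartan}
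u\cdot c=d(u\wedge c)+u\wedge dc.
\end{equation}
Given an idempotent $\ve\in D$, we form the quotient complex
\[E_\bullet(D)=\Lambda^\bullet D/\Lambda^\bullet(\ve D\ve).\]
Our goal is to prove that $E_\bullet(M)$ is exact for $\ve=E_{11}$.

It is convenient to realize this complex inside tensor powers. Let $P(y)=\ve y\ve$, and let $\Alt$ be the antisymmetrizing projection of $D^{\ot k}$. Then $\Pi=\Alt\circ(1-P^{\ot k})$ is a projection with the same kernel as the quotient map $D^{\ot k}\to E_k(D)$. We identify $E_k(D)$ with $\Pi(D^{\ot k})$. Define $\delta:D^{\ot(k+1)}\to D^{\ot k}$ by formula \eqref{eq:CE} with $\ot$ in place of $\wedge$, followed by $\Pi$. Then
\[\delta\Pi=\Pi\delta=\delta,\qquad\delta^2=0,\]
and $\delta$ restricts to the differential of $E_\bullet(D)$. In particular, $\delta b$ is a boundary in $E_k(D)$ for every $b\in D^{\ot(k+1)}$.

The algebra $R^{\ot k}$ acts on $M^{\ot k}$ by left multiplication. For $\bg\in\Gamma^k$ and $F\subset\Gamma^k$, set
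\[M_\bg=M_{\gamma_1}\ot\dots\ot M_{\gamma_k},\qquad M_F=\bigoplus_{\bg\in F}M_\bg .\]
These are flat $R^{\ot k}$-modules by (S1). For $f\in R$, let $f^{(i)}\in R^{\ot k}$ be $f$ placed in the $i$-th factor.

A \emph{substitution} $\tau:[k]\to[l]$ is a pair $(p,\nu)$, where $p:[k]\to[l]$ is a map and $\nu\in\Gamma^k$. We compose substitutions as the maps $\Gamma\times[k]\to\Gamma\times[l]$, $(\gamma,i)\mapsto(\gamma+\nu_i,p(i))$. We call $\tau$ \emph{surjective} if $p$ is surjective. A substitution induces a homomorphism
\[\tau_*:R^{\ot k}\to R^{\ot l},\qquad f^{(i)}\mapsto(\sigma^{\nu_i}f)^{(p(i))},\]
and $(\pi\tau)_*=\pi_*\tau_*$. The ideal $I_\tau=\ker\tau_*$ is generated by the elements
\begin{equation}\label{eq:gens}
f^{(i)}-(\sigma^{\nu_i-\nu_{i'}}f)^{(i')}\qquad(f\in R,\ p(i)=p(i')).
\end{equation}
Two surjective substitutions $[k]\to[j]$ are \emph{equivalent} if they have the same partition of $[k]$ into fibres and the same differences $\nu_i-\nu_{i'}$ within each fibre. Equivalent substitutions have the same ideal.

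For $k\ge1$ and $j\ge0$, let $\CI_j(k)$ be the set of ideals of $R^{\ot k}$ which contain a finite product of ideals $I_\pi$ of substitutions $\pi:[k]\to[j]$. The empty product is the unit ideal. The set $\CI_j(k)$ is closed under products, and
\begin{equation}\label{eq:ends}
\CI_0(k)=\{R^{\ot k}\},\qquad 0\in\CI_k(k).
\end{equation}

\begin{lem}\label{lem:ideals}
\begin{enumerate}
\item If $\tau:[k]\to[l]$ is a substitution and $J\in\CI_j(l)$, then $\tau_*^{-1}(J)\in\CI_j(k)$.
\item If $1\le j\le k$ and $J\in\CI_j(k)$, then $\bigcap_{\pi\in\CS}I_\pi^\ell\subset J$ for some $\ell\ge1$ and some finite nonempty set $\CS$ of surjective substitutions $[k]\to[j]$.
\item If $\pi,\pi':[k]\to[j]$ are surjective and inequivalent, then $I_\pi+I_{\pi'}\in\CI_{j-1}(k)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) follows from $\tau_*(I_{\pi\tau})\subset I_\pi$.

(2) A substitution $[k]\to[j]$ can be made surjective by splitting its fibres, and this only decreases its ideal. So $J$ contains a product of ideals of surjective substitutions. For ideals $I,I'$ of the noetherian ring $R^{\ot k}$, the Artin--Rees lemma gives $I^\ell\cap I'\subset II'$ for large $\ell$. The assertion follows by induction on the number of factors.

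(3) Suppose first that $\pi$ and $\pi'$ have the same fibres. Then some pair $i,i'$ in one fibre has distinct differences $\alpha$ for $\pi$ and $\alpha'$ for $\pi'$. By \eqref{eq:gens}, $I_\pi+I_{\pi'}$ contains $(\sigma^\alpha f-\sigma^{\alpha'}f)^{(i')}$ for all $f$. Hence it is the unit ideal by (S2).

Suppose now that the fibres differ. Both partitions have $j$ parts, so some pair $i,i'$ lies in one fibre of $\pi'$ and in two fibres of $\pi$. Add to $I_\pi$ the generators \eqref{eq:gens} of $I_{\pi'}$ for this pair. The resulting ideal is that of a substitution $[k]\to[j-1]$ in which the two fibres are merged.
\end{proof}

The next lemma is a form of the Chinese remainder theorem.

\begin{lem}\label{lem:glue}
Let $\CT$ be a finite set of surjective substitutions $[k]\to[j]$ and let $\ell\ge1$. There is $K\in\CI_{j-1}(k)$ with the following property. Let $V$ be an $R^{\ot k}$-module, and let $b_\pi\in KV$ $(\pi\in\CT)$ depend only on the equivalence class of $\pi$. Then there is $b\in V$ such that $b-b_\pi\in I_\pi^\ell V$ for all $\pi\in\CT$.
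\end{lem}
\begin{proof}
We may assume that the elements of $\CT$ are pairwise inequivalent. Set $Q_\pi=\prod_{\pi'\ne\pi}I_{\pi'}^\ell$. The ideal $I_\pi^\ell+Q_\pi$ contains $\prod_{\pi'\ne\pi}(I_\pi+I_{\pi'})^{2\ell}$, so it lies in $\CI_{j-1}(k)$ by Lemma \ref{lem:ideals}(3). Let $K=\prod_\pi(I_\pi^\ell+Q_\pi)$. Each $b_\pi\in KV$ is congruent modulo $I_\pi^\ell V$ to some $y_\pi\in Q_\pi V$, and we take $b=\sum_\pi y_\pi$.
\end{proof}

\subsection{The unfolded algebra}
Let $\bG=\Gamma/n\Gamma$ with $n\ge1$, and let $\tM$ be the algebra \eqref{eq:unfold}. It is associative and $\Gamma$-graded by $\deg a^r=\deg a$. The map
\[\iota:M\to\tM,\qquad a\mapsto\sum_{r\in\bG}a^r,\]
is a graded homomorphism, and the commutation rule in (S1) holds in $\tM$. We take $\ve=\iota(E_{11})$ in $\tM$, and we define $\tM_\bg$ and $\tM_F$ as for $M$.

An element $b\in\tM^{\ot k}$ is a family of components $b(\mathbf r)\in M^{\ot k}$ indexed by $\mathbf r\in\bG^k$. For a substitution $\pi=(p,\nu):[k]\to[j]$, define
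\[\pi^*:\bG^j\to\bG^k,\quad(\pi^*\mathbf s)_i=s_{p(i)}-\nu_i,\qquad\text{and}\qquad
\Av_\pi(b)=\frac1{|\bG|^{j}}\sum_{\mathbf s\in\bG^j}b(\pi^*\mathbf s).\]
We have $(\pi\tau)^*=\tau^*\pi^*$. The map $\Av_\pi:\tM^{\ot k}\to M^{\ot k}$ is $R^{\ot k}$-linear, preserves the $\Gamma^k$-grading, and satisfies
\begin{equation}\label{eq:aviota}
\Av_\pi(\iota c)=c\qquad(c\in M^{\ot k}).
\end{equation}
For surjective $\pi$, it depends only on the equivalence class of $\pi$.

The operator $\delta$ on $(k+1)$-fold tensors is a fixed linear combination of maps of the following kind: permute the factors, multiply two adjacent factors, and possibly apply $P^{\ot k}$. We call these maps the \emph{terms} of $\delta$.

\begin{lem}\label{lem:terms}
Let $\phi$ be a term of $\delta$ and let $\bg\in\Gamma^{k+1}$. There is a surjective substitution $\tau=\tau(\phi,\bg):[k+1]\to[k]$ such that
\[\phi(fy)=\tau_*(f)\,\phi(y),\qquad\Av_\pi(\phi b)=\phi(\Av_{\pi\tau}b)\]
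for all $f\in R^{\ot(k+1)}$, $y\in M_\bg$, $b\in\tM_\bg$ and all substitutions $\pi:[k]\to[j]$.
\end{lem}
\begin{proof}
It suffices to find $\tau$ such that the first identity holds and $(\phi b)(\mathbf r)=\phi(b(\tau^*\mathbf r))$ for all $\mathbf r$. These two properties are compatible with composition. They are clear for permutations and for $P^{\ot k}$. For the multiplication $M_\gamma\ot M_{\gamma'}\to M_{\gamma+\gamma'}$, take $\tau:[2]\to[1]$ with $\nu=(0,-\gamma)$. The first property is the identity $(fa)(f'a')=f\sigma^{-\gamma}(f')\,aa'$. The second is \eqref{eq:unfold}, because $\tau^*(r)=(r,r+\gamma)$.
\end{proof}

We now prove stability for $\tM$. An \emph{$\tM$-ring} is an associative algebra $D$ with a homomorphism $\tM\to D$. In such a ring the elements
\[e_r=(E_{11})^r,\qquad e_r'=(1-E_{11})^r\qquad(r\in\bG)\]
are orthogonal idempotents with sum $1$, and $\ve=\sum_re_r$. We call them \emph{labels}.

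A \emph{monomial} is a chain $y_1\wedge\dots\wedge y_k$ with $y_l\in g_lDg_l'$, where $g_l$ and $g_l'$ are labels, called the left and right labels of $y_l$. A monomial is \emph{balanced} if each label occurs equally often on the left and on the right. This common number is the \emph{multiplicity} of the label. For $X\subset\bG$, let $C(X)\subset\Lambda^\bullet D$ be the subcomplex spanned by the balanced monomials with all labels in $\{e_r,e'_r\mid r\in X\}$. Let $E(X)$ be its image in $E_\bullet(D)$.

The labels act on $\Lambda^\bullet D$ by commuting diagonalizable operators, and $C(\bG)$ is the zero weight space. By \eqref{eq:cartan}, the other weight spaces are exact. The same is true for $\Lambda^\bullet(\ve D\ve)$, since $e_r\in\ve D\ve$ and $e'_r$ acts there by zero. Thus
\begin{equation}\label{eq:balanced}
H_\bullet(E_\bullet(D))=H_\bullet(E(\bG)).
\end{equation}

\begin{lem}\label{lem:move}
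For $k,t\ge1$ there is a finite set $B(k,t)\subset\Gamma$, containing $0$ and independent of $n$ and $D$, with the following property. If $B(k,t)$ injects into $\bG$ and $|X|\le t$, then every $k$-cycle of $E(X)$ is a boundary in $E(X+B(k,t))$.
\end{lem}
\begin{proof}
By (S3), there are pairwise disjoint finite sets $S_1,S_2,\dots\subset\Gamma$ with $1\in\sum_{\gamma\in S_a}A_\gamma A_{-\gamma}$ for each $a$. Set
\[t_0=t,\qquad t_{i+1}=t_i+\max_{a\le t_i+1}|S_a|,\qquad B(k,t)=\{0\}\cup\bigcup_{a\le t_{kt}+1}S_a .\]
Lift the cycle to $c\in C(X)$. Then $dc$ involves only the labels $e_s$ with $s\in X$. We remove the labels $e_r'$ from $c$ by subtracting boundaries, which does not change $dc$.

Suppose that after $i<kt$ steps we have $c\in C(X')$, where $X\subset X'\subset X+B(k,t)$ and $|X'|\le t_i$, and that $e_r'$ occurs in $c$ only for $r\in X$. Choose $r$ such that $e_r'$ occurs, and let $p\ge1$ be its largest multiplicity in $c$. The sets $r+S_a\subset\bG$ with $a\le t_i+1$ are pairwise disjoint, so one of them, say $r+S_a$, does not meet $X'$.

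Since $1-E_{11}=\sum_{l\ge2}E_{l1}E_{1l}$, the choice of $S_a$ and \eqref{eq:unfold} give a finite sum
\[e_r'=\sum_\alpha u_\alpha v_\alpha,\qquad u_\alpha\in e_r'De_{s_\alpha},\quad v_\alpha\in e_{s_\alpha}De_r',\quad s_\alpha\in r+S_a .\]
Put $w=\sum_\alpha v_\alpha\wedge(u_\alpha\cdot c)$. This chain lies in $C(X'\cup(r+S_a))$. Neither $e_r'$ nor $e_{s_\alpha}$ occurs in $dc$, so $u_\alpha\cdot dc=0$. Hence \eqref{eq:cartan} gives
\[dw=\sum_\alpha v_\alpha\cdot(u_\alpha\cdot c).\]

Let $y=y_1\wedge\dots\wedge y_k$ be a monomial of $c$ in which $e_r'$ has multiplicity $p'$. As $e_{s_\alpha}$ does not occur in $y$, we have
\[[u_\alpha,y_l]=-y_lu_\alpha,\qquad[v_\alpha,y_l]=v_\alpha y_l,\qquad
[v_\alpha,-y_lu_\alpha]=y_lu_\alpha v_\alpha-v_\alpha y_lu_\alpha .\]
Moreover, $\sum_\alpha y_lu_\alpha v_\alpha=y_le_r'$, which equals $y_l$ for $p'$ values of $l$ and is zero for the others. Therefore $\sum_\alpha v_\alpha\cdot(u_\alpha\cdot y)$ is the sum of $p'y$ and of monomials in which one left and one right occurrence of $e_r'$ have been replaced by some $e_{s_\alpha}$.

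Thus replacing $c$ by $c-dw/p$ lowers the largest multiplicity of $e_r'$ and does not raise that of any other $e_s'$. Also $|X'\cup(r+S_a)|\le t_{i+1}$. The sum of these largest multiplicities is initially at most $kt$. After at most $kt$ steps we therefore have $c\in\Lambda^k(\ve D\ve)$, as required.
\end{proof}

\begin{prop}\label{prop:stable}
For each $k\ge1$, one can choose $n$ so that $H_i(E_\bullet(D))=0$ for all $i\le k$ and all $\tM$-rings $D$.
\end{prop}
\begin{proof}
Set $B_0=\{0\}$ and $B_i=B_{i-1}+B(i,\,i|B_{i-1}|)$. Since $\Gamma$ is finitely generated, we can choose $n$ so that $B_k$ injects into $\Gamma/n\Gamma$. Each set $B(i,\,i|B_{i-1}|)$ with $i\le k$ is contained in $B_k$, so it injects as well.

Choosing a basis of $gDg'$ for every pair of labels gives a basis of $E(\bG)$ consisting of balanced monomials. For such a monomial $y$ of degree $i$, let $X(y)$ be the set of $r$ such that $e_r$ or $e_r'$ occurs in $y$. Then $|X(y)|\le i$, and $dy$ is a combination of basis monomials $y'$ with $X(y')\subset X(y)$.

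We construct linear maps $\eta_i:E(\bG)_i\to E(\bG)_{i+1}$ for $i\le k$ such that
\[d\eta_i+\eta_{i-1}d=1,\qquad\eta_i(y)\in E(X(y)+B_i)\]
for all basis monomials $y$. As $E_0(D)=0$, we start with $\eta_0=0$. Given $\eta_{i-1}$, the chain $y-\eta_{i-1}(dy)$ is a cycle of $E(X(y)+B_{i-1})$. By Lemma \ref{lem:move}, it is the boundary of an element of $E(X(y)+B_i)$, which we take as $\eta_i(y)$. The proposition now follows from \eqref{eq:balanced}.
\end{proof}

We proved exactness for all $\tM$-rings in order to use the method of acyclic models. It gives a homotopy with the continuity needed for descent.

\begin{prop}\label{prop:homotopy}
Let $k$ and $n$ be as in Proposition \ref{prop:stable}. There is a linear map $h:\tM^{\ot k}\to\tM^{\ot(k+1)}$ such that:
\begin{enumerate}
\item $\delta hc=c$ for every cycle $c\in E_k(\tM)$;
\item for each finite $F\subset\Gamma^k$, there is a finite $G\subset\Gamma^{k+1}$ with $h(\tM_F)\subset\tM_G$;
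\item for such $F$ and $G$, each $j\ge0$ and each $K\in\CI_j(k+1)$, there is $J\in\CI_j(k)$ with $h(J\tM_F)\subset K\tM_G$.
\end{enumerate}
\end{prop}
\begin{proof}
We construct linear maps $h_i:D^{\ot i}\to E_{i+1}(D)$ for $i\le k$, natural in the $\tM$-ring $D$, such that
\begin{equation}\label{eq:homotopy}
\delta h_i+h_{i-1}\delta=\Pi .
\end{equation}
We start with $h_0=0$. Suppose that $h_{i-1}$ is given. Let $D_i$ be the free product of $\tM$ with the free algebra $\C\langle y_1,\dots,y_i\rangle$, and let $y=y_1\ot\dots\ot y_i$. By \eqref{eq:homotopy} for $i-1$, the element $z=\Pi y-h_{i-1}\delta y$ is a cycle of $E_i(D_i)$. By Proposition \ref{prop:stable}, we have $z=\delta w$ for some $w\in E_{i+1}(D_i)$.

The element $z$ has degree one in each $y_l$, and $\delta$ and $\Pi$ preserve these degrees. So we may assume that $w$ also has degree one in each $y_l$. Substituting elements of $D$ for the $y_l$ in $w$ then defines a natural linear map $h_i$. Identity \eqref{eq:homotopy} holds on $y$, and hence for every $D$ by naturality.

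Let $h$ be $h_k$ for $D=\tM$. Then (1) follows from \eqref{eq:homotopy}. The element $w$ defining $h$ is a finite sum of tensors $w_1\ot\dots\ot w_{k+1}$. Here the $w_a$ are words in the $y_l$ and in homogeneous elements of $\tM$, and each $y_l$ occurs exactly once in the whole tensor.

For fixed $\bg\in\Gamma^k$, such a tensor defines a map $\psi$ from $\tM_\bg$ to a single $\tM_{\bg'}$. This proves (2). Let $w_{p(l)}$ be the word containing $y_l$, and let $-\nu_l$ be the degree of the part of this word to the left of $y_l$, where $\deg y_a=\gamma_a$ for all $a$. For $\tau=(p,\nu)$, the commutation rule in (S1) gives
\[\psi(fb)=\tau_*(f)\,\psi(b)\qquad(f\in R^{\ot k},\ b\in\tM_\bg).\]
Let $J$ be the product of the finitely many ideals $\tau_*^{-1}(K)$ arising in this way from $\bg\in F$. Then $J\in\CI_j(k)$ by Lemma \ref{lem:ideals}(1), and $h(J\tM_F)$ lies in $K\tM^{\ot(k+1)}\cap\tM_G=K\tM_G$.
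\end{proof}

\subsection{Proof of Theorem \ref{thm:main1} (I)}
We now descend from $\tM$ to $M$. The next proposition says that a homology class has representatives which vanish to any prescribed order along any finite set of shifted diagonals of a given size.

\begin{prop}\label{prop:descent}
Let $k\ge1$, $\theta\in H_k(E_\bullet(M))$ and $0\le j\le k$. There is a finite set $F\subset\Gamma^k$ such that, for every $J\in\CI_j(k)$, the class $\theta$ is represented by a cycle lying in $JM_F$.
\end{prop}
\begin{proof}
Fix $n$ and $h$ as in Proposition \ref{prop:homotopy}. We use induction on $j$. The case $j=0$ is clear from \eqref{eq:ends}.

Let $j\ge1$, and let $F$ be a set that works for $j-1$. Choose $G$ as in Proposition \ref{prop:homotopy}(2). Choose a finite set $F'\supset F$ such that all terms of $\delta$ map $M_G$ into $M_{F'}$. We show that $F'$ works for $j$.

Let $J\in\CI_j(k)$. We make the following choices in turn.
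\begin{itemize}
\item Choose $\CS$ and $\ell$ for $J$ by Lemma \ref{lem:ideals}(2).
\item Let $\CT$ be the set of all $\pi\tau(\phi,\bg)$, where $\pi\in\CS$, $\phi$ is a term of $\delta$ and $\bg\in G$. It is a finite set of surjective substitutions $[k+1]\to[j]$.
\item Choose $K\in\CI_{j-1}(k+1)$ for $\CT$ and $\ell$ by Lemma \ref{lem:glue}.
\item Choose $J'\in\CI_{j-1}(k)$ with $h(J'\tM_F)\subset K\tM_G$ by Proposition \ref{prop:homotopy}(3).
\item Choose a cycle $c\in J'M_F$ representing $\theta$ by the induction hypothesis.
\end{itemize}

Set $\tilde b=h(\iota c)$. Then $\tilde b\in K\tM_G$ and $\delta\tilde b=\iota c$. The elements $\Av_\rho\tilde b$ $(\rho\in\CT)$ lie in $KM_G$ and depend only on the equivalence class of $\rho$. By Lemma \ref{lem:glue}, there is $b\in M_G$ with
\begin{equation}\label{eq:glued}
b-\Av_\rho\tilde b\in I_\rho^\ell M_G\qquad\text{for all }\rho\in\CT .
\end{equation}

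Let $b_\bg$ and $\tilde b_\bg$ denote the homogeneous components. Take $\pi\in\CS$, a term $\phi$ of $\delta$ and $\bg\in G$, and put $\tau=\tau(\phi,\bg)$. From Lemma \ref{lem:terms}, \eqref{eq:glued} and $\tau_*(I_{\pi\tau})\subset I_\pi$ we get
\[\phi(b_\bg)-\Av_\pi(\phi\tilde b_\bg)=\phi\big(b_\bg-\Av_{\pi\tau}\tilde b_\bg\big)\in I_\pi^\ell M_{F'} .\]
Sum over $\bg$ and over the terms of $\delta$, with their coefficients. By \eqref{eq:aviota} we have $\Av_\pi(\delta\tilde b)=\Av_\pi(\iota c)=c$. Hence $\delta b-c\in I_\pi^\ell M_{F'}$ for every $\pi\in\CS$. Since $M_{F'}$ is flat,
\[c-\delta b\in\bigcap_{\pi\in\CS}\big(I_\pi^\ell M_{F'}\big)=\Big(\bigcap_{\pi\in\CS}I_\pi^\ell\Big)M_{F'}\subset JM_{F'} .\]
The cycle $c-\delta b$ represents $\theta$, which completes the induction.
\end{proof}

By \eqref{eq:ends}, we may take $j=k$ and $J=0$ in Proposition \ref{prop:descent}. This gives $\theta=0$, so $E_\bullet(M)$ is exact. Thus $H_\bullet(\fgl_1(A))\to H_\bullet(\fgl_N(A))$ is an isomorphism for every $N$, and hence so is $H_\bullet(\fgl_N(A))\to H_\bullet(\fgl_{N+1}(A))$. Homology commutes with direct limits, so \eqref{eq:LQT} gives Theorem \ref{thm:main1}\,(I).

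\begin{rem}\label{rem:ring}
By duality, the restriction map $H^\bullet(\fgl_\infty(A))\to H^\bullet(\fgl_N(A))$ is a ring isomorphism. If every $HC_k(A)$ is finite-dimensional, then dualizing \eqref{eq:LQT} shows that $H^\bullet(\fgl_N(A))$ is free graded-commutative, with $\dim HC_{k-1}(A)$ generators in degree $k$.
\end{rem}

\subsection{Proof of Theorem \ref{thm:main1} (II)}
Conditions (S1)--(S3) pass from $A$ to $A\ot B$ when $B$ is placed in degree zero. So we may assume that $B=\C$.

Grade $A$ by the eigenvalues of the given operator, and let $\Gamma$ be the subgroup of $\C$, respectively of $\C^\times$, which they generate. The algebra $A$ is generated by finitely many eigenvectors, so $\Gamma$ is finitely generated. In the first case, take $R=\C[X]$ and $\sigma^\gamma(X)=X+\gamma$. In the second, take $R=\C[X^{\pm1}]$ and $\sigma^\gamma(X)=\gamma X$. Map $X$ to $x$. Then (S2) and the commutation rule in (S1) hold. From now on we write $\Gamma$ additively in both cases.

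By the commutation rule, the torsion of the left $R$-module $A$ is a two-sided ideal. If it is nonzero, it contains $1$, so some nonzero $f\in R$ maps to zero in $A$. Then both $f$ and $\sigma^{-\gamma}(f)$ annihilate $A_\gamma$. These two elements are coprime for all but finitely many $\gamma$, which contradicts the assumption on the eigenvalues. Hence $A$ is torsion-free over the principal ideal domain $R$, and therefore flat.

Finally, let $S\subset\Gamma$ be finite. Choose a nonzero homogeneous $a\in A$ with $\deg a\notin S-S$. Since $A$ is simple, we can write $1=\sum_iu_iav_i$, with $u_i,v_i$ homogeneous and all summands of degree zero. For each $i$, at least one of $\deg u_i$ and $\deg u_i+\deg a$ lies outside $S$. So $u_iav_i\in A_\gamma A_{-\gamma}$ for some $\gamma\notin S$. This proves (S3) and Theorem \ref{thm:main1}\,(II).

\section{Proof of Theorem \ref{thm:main2}}

We use Wodzicki's theorem \cite{Wo}: if $Y$ is a smooth irreducible affine variety of dimension $m$ and $\D(Y)$ is its algebra of differential operators, then
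\begin{equation}\label{eq:wodzicki}
HC_k(\D(Y))\cong\bigoplus_{i\ge0}H_{\mathrm{dR}}^{2m-k+2i}(Y).
\end{equation}

\subsection{Proof of Theorem \ref{thm:main2} (I)}
The Weyl algebra $\D_m$ is simple and is generated by $t_1,\dots,t_m,\partial_1,\dots,\partial_m$. The operator $\ad(t_1\partial_1)$ is diagonal in the monomial basis, and every integer is an eigenvalue. So $\D_m$ is a shift algebra by Theorem \ref{thm:main1}\,(II). By \eqref{eq:wodzicki}, the space $HC_k(\D_m)$ is one-dimensional for $k=2m,2m+2,\dots$ and zero otherwise. The assertion follows from Remark \ref{rem:ring}.

\subsection{Basics on the cohomology of $gc_N$}
We recall some facts from \cite{BKV}. The Lie conformal algebra $gc_N$ is the free $\C[\partial]$-module on elements $J^p_{ij}$, where $p\ge0$ and $i,j\in[N]$. Its annihilation algebra is $\g=\fgl_N(\D_1)$, and the modes of the generators are
\[(J^p_{ij})_{(l)}=t^l(-\partial_t)^pE_{ij}\qquad(l\ge0).\]
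To a $k$-cochain $\beta$ of $\g$ and generators $a_1,\dots,a_k$ one assigns the series
\begin{equation}\label{eq:cochain}
\sum_{l_1,\dots,l_k\ge0}\frac{\lambda_1^{l_1}\cdots\lambda_k^{l_k}}{l_1!\cdots l_k!}\,\beta\big((a_1)_{(l_1)},\dots,(a_k)_{(l_k)}\big).
\end{equation}
By \cite[\S6]{BKV}, this identifies the basic complex $\widetilde C^\bullet$ of $gc_N$ with the complex of those Chevalley--Eilenberg cochains of $\g$ for which all the series \eqref{eq:cochain} are polynomials.

The operator $\partial$ acts on $\widetilde C^k$ as multiplication by $\lambda_1+\dots+\lambda_k$. Up to sign, this is the action of the element $\partial_t\in\g$ on cochains. By definition,
\[\widetilde H^\bullet(gc_N)=H^\bullet(\widetilde C^\bullet),\qquad H^\bullet(gc_N)=H^\bullet(\widetilde C^\bullet/\partial\widetilde C^\bullet).\]

\subsection{Proof of Theorem \ref{thm:main2} (II)}
Contraction with an element of $\g$ preserves $\widetilde C^\bullet$. By Cartan's formula, $\g$ therefore acts by zero on $\widetilde H^\bullet(gc_N)$.

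Grade $\Lambda^\bullet\g$ by the eigenvalues of $t\partial_t$, so that $t^l\partial_t^pE_{ij}$ has weight $l-p$. For fixed generators $a_1,\dots,a_k$, only finitely many terms of \eqref{eq:cochain} come from chains of weight zero. Hence
\[\widetilde C^\bullet=C_0^\bullet\oplus C_1^\bullet,\]
where $C_0^\bullet$ is the full dual of the weight zero part of $\Lambda^\bullet\g$, and $C_1^\bullet$ consists of the cochains in $\widetilde C^\bullet$ which vanish on that part.

The element $t\partial_t$ acts invertibly on $C_1^\bullet$, because it only rescales the coefficients in \eqref{eq:cochain} by nonzero numbers. So $C_1^\bullet$ is exact. By \eqref{eq:cartan}, the weight zero part of $\Lambda^\bullet\g$ carries all the homology of $\g$. Together with part (I), this gives
\[\widetilde H^\bullet(gc_N)\cong H^\bullet(\fgl_N(\D_1))\cong\Lambda(\xi_3,\xi_5,\xi_7,\dots).\]

The operator $\partial$ is injective on $\widetilde C^k$ for $k\ge1$, while both $\partial$ and the differential vanish on $\widetilde C^0$. Thus $H^0(\partial\widetilde C^\bullet)=0$ and $H^k(\partial\widetilde C^\bullet)\cong\widetilde H^k(gc_N)$ for $k\ge1$. Under this isomorphism, the inclusion $\partial\widetilde C^\bullet\subset\widetilde C^\bullet$ induces the action of $\partial$ on cohomology. This action is zero since $\partial_t\in\g$. The long exact sequence therefore breaks into short exact sequences
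\[0\to\widetilde H^k(gc_N)\to H^k(gc_N)\to\widetilde H^{k+1}(gc_N)\to0\qquad(k\ge0).\]
This proves Theorem \ref{thm:main2}\,(II).

\begin{rem}
For every $N$, the first dimensions are as follows.
\[\begin{array}{c|ccccccccccc}
k&0&1&2&3&4&5&6&7&8&9&10\\\hline
\dim\widetilde H^k(gc_N)&1&0&0&1&0&1&0&1&1&1&1\\
\dim H^k(gc_N)&1&0&1&1&1&1&1&2&2&2&2
\end{array}\]
\end{rem}

\section{Examples}

In this section we compute the cohomology of three more families of Lie algebras, and we show that (S2) and (S3) cannot be omitted.

\subsection{Differential operators on affine varieties}
Let $Y$ be a smooth irreducible affine variety of dimension $m$ with a nontrivial algebraic action of $\C^\times$. The algebra $\D(Y)$ is simple and finitely generated. If $x$ is the vector field generating the action, then $\ad x$ is diagonalizable. The powers of a function of nonzero weight give infinitely many eigenvalues. Theorem \ref{thm:main1}, Remark \ref{rem:ring} and \eqref{eq:wodzicki} now give the following result.

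\begin{prop}\label{prop:DY}
For every $N\ge1$, the ring $H^\bullet(\fgl_N(\D(Y)))$ is free graded-commutative, with $\sum_{i\ge0}\dim H_{\mathrm{dR}}^{2m+1-k+2i}(Y)$ generators in each degree $k\ge1$.
\end{prop}

\subsection{The algebra $W_{1+\infty}$}
Take $Y=\C^\times$, so that $\D(Y)$ is the algebra of regular differential operators on the circle. By Proposition \ref{prop:DY}, its cohomology as a Lie algebra has exactly one generator in each degree $k\ge2$. The generator of degree two defines the central extension $W_{1+\infty}$. Multiplication by this generator is injective. By the Gysin sequence of the extension, $H^\bullet(W_{1+\infty})$ is therefore the quotient by the ideal which it generates.

\begin{prop}
The ring $H^\bullet(W_{1+\infty})$ is free graded-commutative, with exactly one generator in each degree $k\ge3$.
\end{prop}

\subsection{Quantum torus Lie algebras}
Let $\C_Q$ be generated by $t_0^{\pm1},\dots,t_m^{\pm1}$ subject to $t_it_j=q_{ij}t_jt_i$, where $q_{ii}=1$ and $q_{ij}q_{ji}=1$. Suppose that some $q_{ij}$ is not a root of unity. After renumbering, we may assume that it is $q_{01}$.

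Grade $\C_Q$ by the eigenvalues of conjugation by $t_0$. They form the infinite group $\Gamma=\langle q_{01},\dots,q_{0m}\rangle$, which is the group attached to $\C_Q$ in \cite[\S4.2]{CLTW}. Let $R=\C[t_0^{\pm1}]$ and $\sigma^\gamma(t_0)=\gamma t_0$. Then $\C_Q$ is free over $R$, and (S1) and (S2) hold. Every homogeneous component contains a unit, which gives (S3).

For $m=1$, the space $HC_0(\C_Q)$ is one-dimensional and $HC_k(\C_Q)$ is two-dimensional for all $k\ge1$ (see \cite{Wa}). We obtain the following result.

\begin{prop}
If some $q_{ij}$ is not a root of unity, then $H_\bullet(\fgl_N(\C_Q))\cong\Sym(HC_{\bullet-1}(\C_Q))$ for all $N\ge1$. For the quantum $2$-torus,
\[\sum_{k\ge0}\dim H_k(\fgl_N(\C_Q))\,z^k=(1+z)\prod_{i\ge1}\Big(\frac{1+z^{2i+1}}{1-z^{2i}}\Big)^2 .\]
\end{prop}

\begin{rem}
Let $\Gamma=\Z$. The algebra $A=\C[t^{\pm1}]$, with $\deg t=1$ and $R=\C$, satisfies (S1) and (S3). The algebra $A=A_0=R=\C[x]$, with $\sigma(x)=x+1$, satisfies (S1) and (S2). In both cases $\C$ is a retract of $A$. Since $H_3(\fgl_1(\C))=0$ and $H_3(\fgl_2(\C))\ne0$, the map $H_3(\fgl_1(A))\to H_3(\fgl_2(A))$ is not surjective. Hence neither (S2) nor (S3) can be dropped from Theorem \ref{thm:main1}\,(I).
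\end{rem}

\end{document}
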